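# APPROXIMATING (UNWEIGHTED) TREE AUGMENTATION BELOW 4/3 IN NEAR-LINEAR TIME

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cheriyan and Gao gave a combinatorial algorithm for the unweighted Tree Augmentation Problem (TAP) whose output is within a factor $\frac32+\epsilon$ of a Lasserre relaxation. It runs in time $O(|V|^3+|V|^2m^5)$, where $m$ is the number of input links. We give a deterministic combinatorial algorithm that runs in time $O((|V|+m)\log^2|V|)$ and is within a factor $1.332$ of a constant level of the same hierarchy. The algorithm also has an additive guarantee: if the relaxation has value $Y$ and the tree has leaf set $L$, then it uses at most $(1+\epsilon)Y+0.201|L|$ links. A term proportional to $|L|$ is necessary, even at a linear level. The algorithm solves neither an LP nor an SDP; the relaxation appears only in the analysis.

## 1. Introduction

An instance of TAP consists of a tree $T=(V,\widehat E_T)$ and a set of additional edges, called *links*. A link $uw$ *covers* the tree-edges on the path between $u$ and $w$. The task is to cover all tree-edges with as few links as possible, which is the same as making the graph 2-edge connected.

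Frederickson and JáJá [11] gave a 2-approximation, even with link costs, and TAP is APX-hard [16]. Combinatorial algorithms lowered the guarantee to about 1.875 [19], then to 1.8 [9] and 1.5 [17]. Cheriyan and Gao [6, Theorems 6.1 and 8.11] obtained the guarantee $\frac32+\epsilon$ relative to the Lasserre tightening of an LP that they call $(LP_0)$. Their algorithm does not solve the relaxation, and it takes time $O(|V|^3+|V|^2m^5)$.

A second line of work, begun by Adjiashvili [1], solves a strong LP and uses the solution to split the tree into small pieces. It led to the guarantees $\frac32+\epsilon$ [10], 1.458 [12] and 1.393 [5]. A recent preprint of Kortsarz [15] claims the guarantee $\frac43$ in time $O(m\sqrt{|V|})$, relative to the integral optimum; it leaves integrality ratios open. For arbitrary costs, see [22, 7].

We improve the theorem of Cheriyan and Gao in three respects.

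- The running time drops to $O((|V|+m)\log^2|V|)$.
- The guarantee relative to a constant level of the Lasserre tightening of $(LP_0)$ drops to $1.332$.
- Apart from a factor $1+\epsilon$, the loss is at most $\frac{45}{224}<0.201$ links per leaf. Thus the guarantee approaches 1 when the leaves are few compared with the optimum.

The precise statement is Theorem 5.1. Our level is $O(\epsilon^{-5})$ rather than $O(\epsilon^{-1})$, and the constant in the running time is very large. We do not determine the best ratio obtainable from the hierarchy, and we do not claim that $1.332$ is the limit for slower algorithms. The additive bound is tight up to its constant (Theorem 8.1).

The algorithm first reduces the tree to subtrees with boundedly many leaves, called *twigs*. The reductions in [1, 12, 5] need an LP solution; we use shifting instead, in the manner of Baker [3]. Each twig then chooses a few nodes from which it sends a path of links to its top, and a matching pairs up these paths, saving one link per pair. This kind of pairing comes from the rewiring of Grandoni, Kalaitzis and Zenklusen [12] and the stack analysis of Cecchetto, Traub and Zenklusen [5].

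We make the choices by a local search with a modified objective, in which every node has a price. (A different modified objective is used in [22].) Informally, the analysis asserts the following:

> if the local search stops at a poor solution, then that solution reveals a direction that moves the prices closer to the marginals of the Lasserre solution.

Hence a constant number of gradient steps, in the style of Zinkevich [23], can replace solving the SDP. To perform many local moves at once, we use colour coding [2] with layered searches, as McGregor [18] does for matchings.

Sections 2–4 give notation, the initial LP, and the property of the Lasserre system that we need. Section 5 states the main theorem and describes the preprocessing. Section 6 presents the rest of the algorithm, and Section 7 analyzes it. Section 8 proves the lower bound.

## 2. Preliminaries and notation

**Links and shadows.** We assume that the instance is feasible. A *shadow* of a link is a link whose tree-path is a subpath of its tree-path. Let $E$ consist of the $m$ input links and all their shadows. The algorithm never lists $E$. A shadow in its output is replaced by an input link containing it.

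**The rooted tree.** Fix a root $r$. Every node counts as its own ancestor and descendant. Let $L$ be the set of nodes without children. An *antichain* is a set of nodes none of which is a proper ancestor of another. A path is *vertical* if one end is an ancestor of the other. The *apex* of a link is the highest node on its path, and it divides that path into at most two vertical *halves*.

**Covering vertical paths.** For $v\ne r$, let $up(v)$ be the highest apex of a link covering the edge between $v$ and its parent. Then $E$ contains the link between $v$ and $up(v)$. By induction, $j$ links can cover the path from $v$ to an ancestor $u$ if and only if at most $j$ applications of $up$ lead from $v$ to an ancestor of $u$.

**Vectors.** We write $x(J)=\sum_{e\in J}x_e$ and $z_+=\max\{z,0\}$.

## 3. Initial LP relaxation

Two links *overlap* if their paths share an edge and an end of one lies on the path of the other. An *overlapping clique* is a set of pairwise overlapping links. The relaxation of [6] is

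$$
(LP_0)\qquad \min\ x(E)\quad\text{subject to}\quad
\begin{cases}
\sum_{\ell\text{ covers }\hat e}x_\ell\ge1 & \text{for all }\hat e\in\widehat E_T,\\
x_\ell+x_{\ell'}\le1&\text{for all overlapping }\ell,\ell',\\
0\le x\le1.
\end{cases}
$$

If a cover has an overlapping pair, then one of the two links can be shortened or deleted. So some optimal cover is feasible for $(LP_0)$.

**Fact 3.1.** *Links that cover a common tree-edge, and whose ends below that edge lie on one vertical path, form an overlapping clique.*

## 4. Lasserre tightening and its properties

A solution $y\in\mathrm{Las}_t(LP_0)$ is given by a linear functional $\widetilde{\mathbb E}$ on multilinear polynomials, with $\widetilde{\mathbb E}[1]=1$ and $y_\ell=\widetilde{\mathbb E}[x_\ell]$. It satisfies $\widetilde{\mathbb E}[u^2]\ge0$ and $\widetilde{\mathbb E}[u^2g]\ge0$ for every polynomial $u$ of degree at most $t$ and every constraint $g\ge0$.

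The next lemma is a case of the decomposition theorem of Karlin, Mathieu and Nguyen [14]. We include a proof because we need its last assertion.

**Lemma 4.1.** *Let $J$ be a union of at most $\kappa$ overlapping cliques, where $t\ge2\kappa+1$. Then $y$ is a convex combination $\sum_{Z\subseteq J}\Pr[Z]\,x^Z$, where $x^Z$ is feasible for $(LP_0)$ and agrees on $J$ with the incidence vector of $Z$. For two such sets $J\subseteq J'$, the decomposition for $J'$ refines the one for $J$.*

*Proof.* Let $u$ be a monomial of degree at most $t$ containing an overlapping pair $\ell,\ell'$. Then $0\le\widetilde{\mathbb E}[u^2(1-x_\ell-x_{\ell'})]=-\widetilde{\mathbb E}[u^2]$, so $\widetilde{\mathbb E}[u]=0$.

Expand $\prod_{\ell\in Z}x_\ell\prod_{\ell\in J-Z}(1-x_\ell)$ and delete every monomial containing an overlapping pair. The result $\chi_Z$ has degree at most $\kappa$. Modulo such monomials, $\chi_Z^2=\chi_Z$, and for $\ell\in J$ the product $\chi_Zx_\ell$ is $\chi_Z$ or $0$ according as $\ell\in Z$ or not. Hence $\widetilde{\mathbb E}[\chi_Z]\ge0$, and $\widetilde{\mathbb E}[\chi_Zg]\ge0$ for every constraint $g$.

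Put $\Pr[Z]=\widetilde{\mathbb E}[\chi_Z]$, and put $x^Z=\widetilde{\mathbb E}[\chi_Zx]/\Pr[Z]$ when $\Pr[Z]>0$. When $\Pr[Z]=0$, the constraints $0\le x\le 1$ give $\widetilde{\mathbb E}[\chi_Zx]=0$. Finally, $\sum_Z\chi_Z=1$, and $\chi_Z$ is the sum of $\chi_{Z'}$ over all $Z'\subseteq J'$ with $Z'\cap J=Z$. □

We call the links of $Z$ *present*. By the lemma, we may reveal the present links in up to $\kappa$ cliques, choosing each clique in the light of earlier answers. We call this an *exploration*. It is an ordinary random experiment, and $y$ is the expectation of the final vector $x^Z$. The probability of a given outcome on a given set of links does not depend on the exploration.

From now on, $Y=y(E)$. The covering constraints at the leaves give $|L|\le2Y$.

## 5. Algorithm I: Preprocessing steps

Our main result is the following.

**Theorem 5.1.** *Fix $\epsilon\in(0,1]$, let $q=\lceil40/\epsilon\rceil$, and let $t\ge11q^5$. There is a deterministic combinatorial algorithm for TAP that runs in time $O((|V|+m)\log^2|V|)$ and returns a cover $F$ such that, for every $y\in\mathrm{Las}_t(LP_0)$,*

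$$|F|\ \le\ \epsilon\,y(E)+\min\Big\{1.3312\,y(E),\ \ y(E)+\tfrac{45}{224}|L|\Big\}.$$

*In particular, for $\epsilon=0.0008$, both the approximation guarantee and the integrality ratio of $\mathrm{Las}_t(LP_0)$ are at most $1.332$.*

Put $k=q^2$. All constants in the $O$-notation may depend on $q$.

### 5.1. Levels and parts

The *level* of a node is the least number of links covering its path to $r$. An edge has the level of its lower end. Going from a node to a child raises the level by 0 or 1, and applying $up$ lowers it by exactly 1. If the apex of a link has level $h$, then all edges on its path have level $h$ or $h+1$.

Fix a *shift* $j\in\{0,\dots,q-1\}$; the algorithm tries all shifts. Group the edges by the value of $\lfloor(\text{level}+j)/q\rfloor$. The connected components of the groups are the *parts*. Each part is a rooted tree. A leaf of a part that is not in $L$ is a *stub*.

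A link is *ordinary* if its path lies in one part, and *special* otherwise. Let $E^{sp}$ be the set of special links. Each half of a link meets at most two parts.

**Lemma 5.2.** *Every vertical path inside a part can be covered by $q$ links. Moreover, for some shift,*

$$y(E^{sp})+\#\text{stubs}\le 5Y/q.\tag{1}$$

*Proof.* A part spans at most $q$ levels, which gives the first claim. Each link is special for at most one shift.

Call a node outside $L\cup\{r\}$ *final* if all its children have a larger level than it has. Every stub is final, and a final node is a stub for exactly one shift. The final nodes of one level form an antichain. So a link covers the parent edges of at most four final nodes, and there are at most $4Y$ final nodes. Averaging over the shifts gives (1). □

The analysis uses a shift satisfying (1). Let $\Lambda=|L|+\#\text{stubs}$ be the total number of leaves of parts. Then $\Lambda\le3Y$.

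### 5.2. Trunk and twigs

For $v\ne r$, let $n_v$ be the number of leaves below $v$ in the part containing the parent edge of $v$. That edge belongs to the *trunk* if $n_v\ge k$. The lowest trunk edges of a part have disjoint sets of leaves below them. Hence the trunk is a union of at most $\Lambda/k$ vertical paths inside parts. The algorithm covers it with at most

$$q\Lambda/k\le3Y/q\tag{2}$$

links.

Each highest non-trunk edge of a part, together with the edges below it in that part, forms a *twig*. This edge is the *top edge* of the twig. The nodes of a twig are the lower ends of its edges. A twig has fewer than $k$ leaves, so it can be covered by $kq$ links. By Fact 3.1, the ordinary links covering any one twig edge form a union of at most $k$ overlapping cliques.

An ordinary link that has edges in two twigs is a *cross link*. It covers both top edges and has one end in each of the two twigs.

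### 5.3. Sites and states

For a node $v$ of a twig, let $R_v$ be the path from $v$ to the upper end of the top edge. Let $d(v)\le q$ be the least number of links covering $R_v$.

For an antichain $P$ in twig $i$, let $g_i(P)$ be the least number of links covering the twig edges outside $\bigcup_{v\in P}R_v$. Put

$$f_i(P)=g_i(P)+\sum_{v\in P}d(v).$$

Then $f_i(P)\le2kq$, and deleting a node from $P$ never increases $f_i$.

A cross link *serves* $v$ if it has an end in the twig of $v$ and, together with $d(v)-1$ further links, covers $R_v$. By Section 2, this holds exactly when that end is a descendant of $up^{\,d(v)-1}(v)$.

A *site* is a leaf of a twig or a *branching* node of a twig, that is, a node with at least two children in the twig. Each twig has fewer than $2k$ sites, and the total number $N$ of sites satisfies $N\le2\Lambda\le6Y$. Let $H$ be the graph on the sites in which two sites of different twigs are adjacent if some cross link serves both.

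A *state* $(S,M)$ consists of an antichain of sites $S_i$ in each twig $i$, with $S=\bigcup_iS_i$, and a matching $M$ of $H[S]$. Its *cost* is $f(S)-|M|$, where $f(S)=\sum_if_i(S_i)$. For $vw\in M$, the paths $R_v$ and $R_w$ can be covered together by $d(v)+d(w)-1$ links. So a state yields a cover of all twigs whose size is at most its cost.

**Lemma 5.3.** *The twigs, the graph $H$, and the values $f_i(S_i)$ for all antichains of sites, together with the corresponding covers, can be computed in time $O((|V|+m)\log|V|)$. The graph $H$ has $O(m)$ edges.*

*Proof.* Least common ancestors and tree traversals give $up$, the levels, the parts, the twigs and $d$. Cut every input link into its $O(1)$ pieces inside parts. Every cross link is a shadow of a piece, and that piece serves all the sites it serves. Each piece yields at most $4k^2$ edges of $H$, which are found by ancestor tests.

To compute $g_i(S_i)$, restrict the pieces to twig $i$; each piece meets at most two twigs. Let $z$ be the upper end of the top edge. Form a digraph on $z$, the nodes of the twig and the restricted links. It has an arc of cost 1 from the apex of each link to that link. It has arcs of cost 0 from each link to its ends, from each node to its parent, and from $z$ to each site of $S_i$.

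If a node $v$ is reachable from $z$ using a set $F'$ of links, then $R_v$ is covered by $F'$ and the paths $R_w$, $w\in S_i$. Conversely, if these cover the twig, then every node is reachable, by induction on depth. So $g_i(S_i)$ is the optimum of a directed Steiner tree problem whose terminals are the leaves of the twig. For a constant number of terminals, dynamic programming solves that problem with a constant number of shortest-path computations [8]. (For this use of Steiner trees, see [4].) □

## 6. Algorithm II: Potential function and overall algorithm

### 6.1. Potential function and moves

Given a *price* $p_v\in[0,1]$ for each site, put $h_i(S_i)=2f_i(S_i)-p(S_i)$ and $h(S)=\sum_ih_i(S_i)$. The local search increases

$$\Psi(S,M)=|M|-h(S).$$

A site is *exposed* if it lies in $S$ and is not matched by $M$. A *leg* is an $M$-alternating path of $H$ with between 1 and $q$ edges that ends at an exposed site. It is *augmenting* if its first site is not matched by $M$; that site need not lie in $S$. Otherwise we require the leg to begin with an edge of $M$, and we call it *releasing*.

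A *move* at twig $i$ consists of a new antichain of sites $S_i'$ and a family of disjoint legs such that:

- each augmenting leg starts in $S'_i$;
- each releasing leg starts in $S_i-S'_i$;
- no other site of a leg lies in $S_i-S_i'$.

To apply the move, we switch $M$ along the legs, delete the edges of $M$ that still meet $S_i-S_i'$, and replace $S_i$ by $S_i'$. The result is a state, and $\Psi$ increases by at least the *gain*

$$\#\{\text{augmenting legs}\}-\#\{\text{matched sites of }S_i-S_i'\text{ that start no leg}\}+h_i(S_i)-h_i(S_i').$$

Every gain is at most $3k+4kq\le5kq$. A move is *profitable* if its gain is at least $1/q$.

### 6.2. Sweeps

Number the sites within each twig. A *colour* is either 0 or a triple (site number, type of leg, position in $\{1,\dots,q\}$). Given a colouring of the sites, a move is *well coloured* if the following two conditions hold.

- The sites of $S_i\triangle S_i'$ and the first sites of the legs have colour 0.
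- The colour of every later site of a leg records the number of the first site of that leg, the type of the leg, and its own position.

For any move, these conditions prescribe the colours of at most $2k(q+1)$ sites, and they do so consistently.

Fix a family $\mathcal C$ of $O(\log|V|)$ colourings in which every such prescription occurs. We obtain it from the universal sets of [20], writing colours in binary. That result gives, for constant $s$ and in time $O(n\log n)$, a family of $O(\log n)$ binary strings of length $n$ that shows every pattern on every $s$ positions.

For a state and a colouring, a *sweep* visits the twigs in order. At twig $i$ it does the following.

1. For each site of colour 0, it searches for a correctly coloured leg that starts there and avoids all sites marked *used*. Legs from different sites of the twig are automatically disjoint.
2. It tries every antichain $S_i'$ that differs from $S_i$ only in sites of colour 0, together with all applicable legs from step 1.
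3. If one of these moves is profitable, it *selects* one such move and marks the sites of nonzero colour on its legs as used.

The selected moves belong to distinct twigs and have disjoint legs. Only sites of colour 0 are removed from $S$, so no selected move disturbs a leg of another. They can therefore be applied simultaneously, and $\Psi$ increases by at least the sum of their gains.

A sweep takes time $O(|V|+m)$. Indeed, the colours turn the searches into depth-first searches in a layered digraph. A site from which a search fails can be deleted for the rest of the sweep. Each arc is thus discarded at most once, and each successful search takes $O(q)$ additional steps.

### 6.3. Summary of the algorithm

We use two choices of parameters,

$$(\rho,\lambda,c)=(0.33,\ 0.067,\ 10)\qquad\text{and}\qquad(\rho,\lambda,c)=(0,\ \tfrac17,\ 7).$$

Both satisfy $\rho+c\lambda=1$. Put $\theta_v=(1-\lambda)/2$ for a leaf site, and $\theta_v=\lambda(c-n_v)_+/2$ for a branching site. Let $\delta=1/(20k^2q^3)$.

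> **Algorithm 1.**
>
> For each shift and each choice of parameters, perform the preprocessing, set $p:=0$, and repeat the following *stage* $q^2$ times.
>
> 1. Set $S:=\emptyset$ and $M:=\emptyset$.
> 2. Run a sweep on $(S,M)$ for each colouring in $\mathcal C$. If these sweeps select at least $\delta N$ moves in total, apply the moves of the sweep that selects the most, and repeat this step.
> 3. Record the state, and let $s$ be the incidence vector of $S$.
> 4. Replace each $p_v$ by the point of $[0,1]$ nearest to $p_v+(2\theta_v-s_v-p_v)/q$.
>
> Among the covers given by the recorded states together with their trunk covers, return a smallest.

**Lemma 6.1.** *Algorithm 1 runs in time $O((|V|+m)\log^2|V|)$.*

*Proof.* Since $f(S)\ge f(\emptyset)$, the potential can rise by at most $3N/2$ in a stage. Each repetition of step 2 raises it by at least $\delta N/(q|\mathcal C|)$. So a stage has $O(\log|V|)$ repetitions, each with $O(\log|V|)$ sweeps. There are constantly many stages, so the prices are rationals of constant size. □

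## 7. Analysis of the algorithm

We first derive a reference state from $y$. We then compare the state recorded in one stage with it, and finally we average over the stages.

The reference state is available only through explorations. The expectation of a sum is therefore always defined term by term. Each exploration below reveals at most $4k^2(q+1)\le5q^5$ cliques, so Lemma 4.1 applies.

### 7.1. The reference state

Let $Z_i$ be the set of present cross links that meet twig $i$. Revealing it takes at most $k$ cliques. By Fact 3.1, the ends of these links in the twig are distinct and form an antichain $P_i$.

**Lemma 7.1.** *From $Z_i$ one can define an antichain of sites $S_i^*$, and assign to its sites distinct links of $Z_i$ that serve them, so that*

$$f_i(S^*_i)-|S_i^*|\le g_i(P_i).$$

*If a link is assigned to a branching site, then its end in the twig is not in $L$.*

*Proof.* Start with $P=P_i$, and assign each link to its end. Then $d=1$ on $P$, so $f_i(P)-|P|=g_i(P_i)$. We modify $P$ without increasing $f_i(P)-|P|$.

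Suppose that $v\in P$ is not a site. Then it has exactly one child in the twig. Take an optimal cover for $g_i(P)$. Since $P$ is an antichain, some link $\ell$ of this cover covers the edge from $v$ to that child. Restrict $\ell$ to the twig, and let $u$ be its end below $v$.

**Case 1:** the path of $\ell$ lies in $R_u$. Replace $v$ by $u$. Then $g_i$ falls by at least 1, and $d(u)\le d(v)+1$. If $d(u)=d(v)+1$, the link assigned to $v$ serves $u$, and we assign it to $u$. Otherwise $f_i$ has fallen by at least 1, and we delete $u$ from $P$.

**Case 2:** otherwise. The apex $a$ of $\ell$ is then a branching node above $v$, and $\ell$ covers the path from $v$ to $a$. If another node of $P$ lies below $a$, delete $v$; this lowers $f_i$ by at least 1. If not, replace $v$ by $a$; this does not increase $g_i$. When $d(a)=d(v)$, the link assigned to $v$ serves $a$, and we assign it to $a$. When $d(a)<d(v)$, the value $f_i$ has fallen by at least 1, and we delete $a$.

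In both cases $P$ remains an antichain. Case 1 moves a node downwards, and Case 2 finishes with it, so the process terminates. A node that is initially a leaf is never moved, which gives the last claim. □

Fix one such definition for each $Z_i$. Let $S^*=\bigcup_iS_i^*$, and let $M^*$ join two sites when the same cross link is assigned to both. This is a matching of $H$. Put

$$o_v=\Pr[v\text{ is matched by }M^*],\qquad C^*=\mathbb E f(S^*)-\tfrac12\sum_vo_v.$$

**Lemma 7.2.** *We have*

$$C^*\le Y+3y(E^{sp}),\qquad\sum_vn_vo_v\le\Lambda,\qquad\sum_{v\text{ branching}}o_v\le2Y-|L|.$$

*Proof.* The second inequality holds because each $S_i^*$ is an antichain. For the third, the ends of links have total $y$-weight $2Y$, of which at least $|L|$ lies at $L$; now apply the last claim of Lemma 7.1.

For the first inequality, note that a present cross link contributes at most 1 to $|S^*|-|M^*|$. So Lemma 7.1 gives

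$$C^*\le y(\text{cross links})+\sum_i\mathbb E\,g_i(P_i).\tag{3}$$

To bound $g_i(P_i)$, reveal $Z_i$ and regard the paths $R_v$, $v\in P_i$, as covered. Then repeat the following step until the twig is covered or $kq$ steps have been made.

> Take a lowest uncovered edge of the twig, with lower end $v$, and reveal the ordinary links covering it. If one is present, buy it. Otherwise *mark* the edge and buy the link from $v$ to $up(v)$.

Since $g_i(P_i)\le kq$, the number of steps is at least $g_i(P_i)$. Let $x$ be the final vector of this exploration. The present links that were bought are distinct, are not cross links, and have $x$-value 1.

Each marked edge is covered by special links of total $x$-value at least 1. By the choice of $up(v)$, no half of a link covers two marked edges. So the number of marks is at most the $x$-weight of the halves of special links that meet the twig.

Take expectations and sum over the twigs. An ordinary link that is not a cross link meets at most one twig, and each half of a special link meets at most two. Hence

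$$\sum_i\mathbb E\,g_i(P_i)\le y(\text{ordinary links that are not cross links})+4y(E^{sp}).$$

Together with (3), this proves the lemma. □

### 7.2. The state recorded in one stage

Fix a stage, with prices $p$ and recorded state $(S,M)$.

**Lemma 7.3.** *We have*

$$2\big(f(S)-|M|-C^*\big)\le\sum_v\big(o_v-o_vs_v+p_vs_v-p_vo_v\big)+4N/q.$$

*Proof.* Consider the paths of $M\triangle M^*$. Their ends are of four types:

| Type | Relation to $(S,M)$ | Relation to $(S^*,M^*)$ |
|---|---|---|
| $a$ | exposed | matched |
| $b$ | outside $S$ | matched |
| $c$ | matched | outside $S^*$ |
| $e$ | matched | in $S^*$, unmatched |

The $M^*$-edge at a site is determined by revealing $Z_i$ for at most two twigs. So a single exploration can follow these paths for $q$ steps from all sites of one twig, or in both directions from one site.

Call a path *short* if it has at most $q$ edges. Let $N_a,N_c,N_e$ be the expected numbers of sites of the indicated types. Let $N_{aa},N_{ab},N_{ac},N_{ae}$ be the expected numbers of short paths with the indicated ends. The event that a specified short path is a component has the same probability whichever site it is explored from. So these paths may be counted from either end.

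If a site of type $a$ starts a path that is not short, consider the first $q+1$ sites of that path. An exploration from any given site shows that it lies on at most two such initial segments. So the expected number of these starting sites is at most $2N/q$. Also $N_{ae}\le N_e$. Therefore

$$o(S)-2|M|=N_a-N_c-N_e\le2N_{aa}+N_{ab}+N_{ac}-N_c+2N/q.\tag{4}$$

We define two kinds of *test moves*.

- For each twig $i$, take $S_i'=S_i^*$. The legs are the short paths that start in this twig at a site of type $b$ or $c$ and end at a site of type $a$.
- For each short path with two ends of type $a$, choose one end by a fixed order. Take the path as a single augmenting leg at the twig of that end, with $S'_i=S_i$.

These are valid moves. For the first kind, this is because every later site of a leg is matched by $M^*$ and so lies in $S^*$. Let $G$ be the expected total gain of the moves of the first kind, plus $2N_{aa}$. Then

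$$G=2N_{aa}+N_{ab}+N_{ac}-N_c+h(S)-\mathbb E\,h(S^*).\tag{5}$$

We claim that $G\le2N/q$. The last sweeps of the stage selected fewer than $\delta N$ moves in total. A profitable test move is well coloured for some colouring in $\mathcal C$. In the sweep for that colouring, either a move was selected at the same twig, or a site on one of its legs was marked used.

Each twig has at most $1+2k$ test moves, and each selected move marks at most $2kq$ sites. An exploration from a marked site shows that the expected number of test moves with a leg through it is at most 1. So the expected number of profitable test moves is at most $(1+2k+2kq)\delta N\le4kq\,\delta N$.

Each profitable test move contributes at most $5kq$ to $G$. The remaining test moves are of the first kind, so there are at most $N$ of them, and each contributes less than $1/q$. Thus $G\le20k^2q^2\delta N+N/q=2N/q$, as claimed.

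Now (4) and (5) give

$$h(S)-2|M|\le\mathbb E\,h(S^*)-o(S)+4N/q.$$

Substitute $h=2f-p$. The lemma follows from $2\,\mathbb Ef(S^*)=2C^*+\sum_vo_v$ and $\mathbb E\,p(S^*)\ge\sum_vp_vo_v$. □

### 7.3. Averaging over the stages

If $p=o$, then the sum in Lemma 7.3 equals $\sum_vo_v(1-o_v)$, whatever $S$ is. The algorithm does not know $o$. We show that it nevertheless attains the following tangent upper bound on that quantity:

$$B=\sum_v\big(\theta_v^2+(1-2\theta_v)o_v\big).$$

**Lemma 7.4.** *Some recorded state has cost at most $C^*+B/2+13N/(4q)$.*

*Proof.* In a given stage, let $\gamma_v=2\theta_v-s_v-p_v$. Then $|\gamma_v|\le2$. Expanding the right-hand side verifies the identity

$$o_v-o_vs_v+p_vs_v-p_vo_v=\theta_v^2+(1-2\theta_v)o_v+(o_v-p_v)\gamma_v-(\theta_v-p_v)^2.$$

So the sum in Lemma 7.3 is at most $B+\sum_v(o_v-p_v)\gamma_v$.

Let $p_v'$ be the price in the next stage. Since $o_v\in[0,1]$, rounding a price into $[0,1]$ does not move it away from $o_v$. Hence

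$$(o_v-p_v')^2\le(o_v-p_v)^2-\tfrac2q(o_v-p_v)\gamma_v+\tfrac4{q^2}.$$

Summing over the $q^2$ stages shows that the values $(o_v-p_v)\gamma_v$ add up to at most $5q/2$ for each site. So in some stage $\sum_v(o_v-p_v)\gamma_v\le5N/(2q)$. Apply Lemma 7.3 to that stage. □

### 7.4. Completing the proof

**Lemma 7.5.** *For the first choice of parameters, $B\le0.3312\,\Lambda+0.33\,(2Y-|L|)$. For the second, $B\le\frac{45}{112}\Lambda$.*

*Proof.* Let $A_c(j)$ be the maximum of $\sum_{v\text{ branching}}(c-n_v)_+^2$ over rooted trees with $j$ leaves. Splitting a node with three or more children only adds a term. So $A_c(1)=0$ and

$$A_c(j)=(c-j)_+^2+\max_{0<i<j}\big(A_c(i)+A_c(j-i)\big).$$

The values for $1<j<c$ are as follows.

| $j$ | 2 | 3 | 4 | 5 | 6 | 7 | 8 | 9 |
|---|---|---|---|---|---|---|---|---|
| $A_{10}(j)$ | 64 | 113 | 164 | 202 | 244 | 286 | 332 | 367 |
| $A_7(j)$ | 25 | 41 | 59 | 70 | 85 | | | |

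For $j\ge c$, the first term of the recurrence vanishes. By induction, $A_c(j)\le\alpha_cj$ for all $j$, where $\alpha_{10}=41.5$ and $\alpha_7=14.75$.

We have $1-2\theta_v=\lambda$ at a leaf site and $1-2\theta_v\le\rho+\lambda n_v$ at a branching site. So Lemma 7.2 gives

$$B\le\Big(\frac{(1-\lambda)^2}4+\frac{\alpha_c\lambda^2}4+\lambda\Big)\Lambda+\rho\,(2Y-|L|).$$

The coefficient of $\Lambda$ is $0.331195\ldots$ for the first choice and $\frac{45}{112}$ for the second. □

*Proof of Theorem 5.1.* Lemma 6.1 gives the running time. Take a shift satisfying (1). By (2), Lemmas 7.2 and 7.4, and $N\le6Y$, each choice of parameters gives

$$|F|\le Y+3y(E^{sp})+\frac B2+\frac{22.5\,Y}q.$$

By Lemma 7.5 and $|L|\le2Y$, the better choice has

$$\frac B2\le\min\Big\{0.3312\,Y,\ \tfrac{45}{224}|L|\Big\}+\#\text{stubs}.$$

By (1), we have $3y(E^{sp})+\#\text{stubs}\le15Y/q$. The error terms add up to at most $37.5\,Y/q\le\epsilon Y$. □

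## 8. The additive term is necessary

**Theorem 8.1.** *There is a constant $\eta>0$ and an infinite family of instances such that, for $t=\lfloor\eta|L|\rfloor$, the relaxation $\mathrm{Las}_t(LP_0)$ has value $|L|/2$, while every cover has at least $|L|/2+\eta|L|$ links.*

*Proof.* We use the theorem of Grigoriev [13] and Schoenebeck [21]. For a sufficiently large constant $\Delta$, a random system of $\Delta n$ equations modulo 2, each in three of $n$ variables, has the following properties with high probability. Every assignment violates at least a third of the equations, and there is a Lasserre solution of level $\Omega(n)$ that satisfies all of them.

Delete the equations containing a variable that occurs more than $D$ times. For a large constant $D$, Markov's inequality shows that some such system loses at most $\Delta n/6$ equations. Every assignment still violates at least $\Delta n/6$ of the remaining ones. Write each remaining equation as four clauses, and discard unused variables.

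For each clause, attach a node to the root. Give it a pair of leaves for each of its three literals. For each variable, attach two further leaves $z,z'$ to the root, and form a cycle of links that visits, in order:

1. the leaf $z$;
2. the pairs of its positive occurrences, one pair after another;
3. the leaf $z'$;
4. the pairs of its negative occurrences.

This cycle is even. Of its two perfect matchings, one contains the links inside all positive pairs and none inside negative pairs, and the other does the reverse. Let them represent the values false and true, respectively. A union of such matchings covers the edge above a clause exactly when the corresponding assignment satisfies that clause.

Substitute the appropriate literal for the LP variable of each cycle link, and 0 for each proper shadow. The objective becomes $|L|/2$. Two overlapping cycle links share a leaf, so their literals are complementary. Thus all constraints of $(LP_0)$ hold identically, except the covering constraints of the clause edges. Each of those is a function of the three variables of one equation and is nonnegative whenever that equation holds. Modulo the equation, it is therefore the square of a polynomial of degree at most 3. So the Lasserre solution transfers to $(LP_0)$ at level $\Omega(n)$.

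Now take any cover, and replace its shadows by input links. On each cycle it uses either a perfect matching or at least one link more. Every equation whose three cycles all carry perfect matchings is satisfied by the values they represent. Hence at least $\Delta n/(6D)$ cycles use an extra link. Since $|L|=\Theta(n)$, the theorem follows. □
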